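\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hs}{\mathring{H}^1_\sigma}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Failure of the Energy Equality in $\R^3$]{Failure of the Energy Equality for Steady-State Solutions of the Navier-Stokes Equation in the Whole Space}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the steady Navier-Stokes equation in $\R^3$ with zero velocity at infinity. We construct smooth solutions with any prescribed Dirichlet integral whose force is arbitrarily small in the dual of the energy space and in any given Sobolev norm. Their dissipation is paid for by energy arriving from infinity. Hence the energy equality, the energy inequality and the \textit{a priori} bound on the Dirichlet integral all fail for general solutions with finite Dirichlet integral, in the whole space and in every exterior domain. This gives a negative answer to Leray's question on the energy equality in the remaining case, that of a fluid at rest at infinity. We also show that the Liouville theorem is false for the unforced linear system with a divergence free drift, even when the drift is arbitrarily close to the solution in the Dirichlet norm.
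\end{abstract}

\maketitle

\section{Introduction}

The velocity $u$ and pressure $p$ of a viscous incompressible fluid subject to a force $f$ satisfy the Navier-Stokes equations
\[
u_t+u\cdot\nabla u+\nabla p=\nu\triangle u+f,\qquad \nabla\cdot u=0 .
\]
We are concerned with solutions in $\R^3$ which do not depend on time:
\begin{equation}\label{steady}
U\cdot\nabla U+\nabla p=\nu\triangle U+f,\qquad \nabla\cdot U=0 .
\end{equation}
The condition at infinity is imposed by asking that $U$ belong to $\Hs$, the closure of the divergence free test functions in the norm $\|\nabla\cdot\|_2$. Such solutions are called \textit{D-solutions}. The natural space of forces is the dual $(\Hs)'$.

The most basic statement about (\ref{steady}) is that the power dissipated equals the power supplied:
\begin{equation}\label{energy}
\nu\|\nabla U\|_2^2=\langle f,U\rangle .
\end{equation}
It implies the bound
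\begin{equation}\label{apriori}
\|\nabla U\|_2\leq\nu^{-1}\|f\|_{(\Hs)'} .
\end{equation}
In a bounded domain (\ref{energy}) is obtained by testing the equation with $U$. In the whole space both sides of (\ref{energy}) are still finite. But the integration by parts leaves a flux through large spheres which is cubic in $U$, and $U$ is only known to lie in $L^6$. Whether this flux vanishes is a question that goes back to Leray \cite{Leray}. For $f=0$ it is the Liouville problem.

The purpose of this paper is to show that the flux need not vanish, and that it can supply all but an arbitrarily small fraction of the dissipation.

\subsection{Statement of Results}

For each $f\in(\Hs)'$, Leray's method gives at least one D-solution for which (\ref{energy}) holds with ``$\leq$''. If the velocity at infinity is a \textit{nonzero} constant, Heck, Kim and Kozono \cite{HKK} proved that every weak solution with a force in the dual space satisfies the appropriate form of the energy equality. For zero velocity at infinity the equality has been known only under additional hypotheses, such as $U\in L^{9/2}$; see \cite[Sections X.2 and X.9]{Galdi}. The same is true of the Liouville theorem, for which we refer to \cite{Chae,KPR,Seregin} and the recent papers \cite{KTW,WY,Wu}. The unforced weak solutions of Zhao \cite{Zhao} have finite energy but are not D-solutions.

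The question arises directly in the work of Bjorland and Schonbek \cite{BS}, which is our starting point. They take forces in $X=L^2_\sigma\cap(\Hs)'$ and construct a solution with finite energy when $f$ is small and has no low frequencies (see \cite{BBIS} for more general small forces). Their uniqueness theorem assumes (\ref{apriori}) and $U\in L^2$. They point out that they cannot test the equation with a field which is merely in $\Hs$, and suggest that another technique might enlarge the uniqueness class. Our first theorem shows that the obstruction is real.

\begin{Theorem}\label{main}
There is a number $\alpha>1/2$ with the following property. Given $\nu,M,\eta>0$ and $m\in\mathbb{N}$, there are a smooth force $f\in X$ and a smooth axisymmetric solution $U\in\Hs$ of (\ref{steady}) such that
\begin{itemize}
\item[(i)] $\|\nabla U\|_2=M$;
\item[(ii)] $\|f\|_X+\|f\|_{H^m}\leq\eta$;
\item[(iii)] $\|U\|_{C^m}\leq\eta$, $\triangle U\in X$, and $\sup_x(1+|x|)^{\alpha}|U(x)|<\infty$.
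\end{itemize}
\end{Theorem}

\begin{Remark}
Any force can be made small in $X$ by a dilation, but the Dirichlet integral shrinks with it. The content of the theorem is that the dilation invariant ratio $\|f\|_{(\Hs)'}/\|\nabla U\|_2$ can be arbitrarily small. Thus the Liouville theorem cannot follow from any estimate of $\|\nabla U\|_2$ in terms of $\|f\|_X$ and $\|f\|_{H^m}$.
\end{Remark}

\begin{Theorem}\label{consequences}
Let $\nu>0$.
\begin{itemize}
\item[(i)] There are smooth D-solutions with forces in $X$ for which $\nu\|\nabla U\|_2^2>\langle f,U\rangle$, and others for which $\nu\|\nabla U\|_2^2<\langle f,U\rangle$.
\item[(ii)] Let $f_1\in X$ be a force for which (\ref{steady}) has a solution in $L^2\cap\Hs$, for instance any force covered by \cite{BS}. Then every neighborhood of $f_1$ in $X$ contains forces having D-solutions with arbitrarily large Dirichlet integral.
\item[(iii)] In any exterior domain $\mathcal{D}$, and for any $M,\eta,m$, there is a smooth D-solution which vanishes on $\partial\mathcal{D}$, has $\|\nabla U\|_2\geq M$, and has a force of norm at most $\eta$ in $(\Hs(\mathcal{D}))'$ and in $H^m(\mathcal{D})$.
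\end{itemize}
\end{Theorem}

The last theorem involves no force. It concerns the linear system on which the iteration of \cite{BS} is based. For the corresponding scalar equation the maximum principle excludes such solutions.

\begin{Theorem}\label{linear}
For every $\nu,\eta>0$ there are smooth fields $U,v\in\Hs$ such that
\[
U\cdot\nabla v+\nabla p=\nu\triangle v,\qquad \|\nabla U\|_2=1,\qquad \|\nabla(v-U)\|_2\leq\eta .
\]
\end{Theorem}

\begin{Remark}
We do not settle the Liouville problem itself, which asks for $v=U$ in Theorem \ref{linear}. Our forces decay slowly and contain low frequencies, so the energy equality remains open for compactly supported forces and for the exact class of \cite{BS}. Our exponent is $\alpha\approx0.518$, and we have not tried to approach the value $2/3$ which corresponds to $L^{9/2}$.
\end{Remark}

The closest counterexamples we know are those of Cheskidov and Luo \cite{CL} to the energy balance of the forced time dependent equation, and those of Zhikov \cite{Zhikov} to uniqueness for scalar equations with singular drift. In both the defect is created at small scales. Here it is created at infinity, by smooth fields.

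Several ingredients of the proof are classical. Force-free fields matched across concentric spheres appear in Chandrasekhar \cite{Chandra}. Transport through thin layers along separatrices is familiar from cellular flows \cite{Childress}. The amplification of swirl by axial stretching is the mechanism of the Burgers vortex \cite{Burgers}. Treating the mean stress of a fast wave as a force on the slow flow is standard, for instance in convex integration \cite{DS}.

\subsection{Notation}

We write $\mathcal{V}$ for the divergence free fields in $C_0^\infty$, $L^2_\sigma$ for their closure in $L^2$, and $\mathbb{P}$ for the Leray projection. The space $\Hs$ consists of the divergence free fields in $L^6$ with gradient in $L^2$. We set
\[
\|g\|_{-1}=\sup\{\langle g,\phi\rangle:\phi\in\mathcal{V},\ \|\nabla\phi\|_2\leq1\},\qquad \|g\|_X=\max\{\|g\|_2,\|g\|_{-1}\}.
\]
Thus $\|\dv F\|_{-1}\leq\|F\|_2$ and $\|g\|_{-1}\leq C\|g\|_{6/5}$. Gradients do not contribute to $\|\cdot\|_{-1}$, and $g\equiv g'$ means that $g-g'$ is a gradient.

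Cylindrical coordinates are $(r,\theta,z)$, and $\rho=|x|$, $\langle\rho\rangle=1+\rho$. A function of $(r,z)$ may also be regarded as a function on $\R^5=\R^4\times\R$, where the Laplacian is $\triangle_5=\partial_r^2+3r^{-1}\partial_r+\partial_z^2$.

\section{Preliminaries}

We begin with a formal description of the mechanism. Give the fluid a small viscosity $\tau$ and take a steady Euler flow $U_0\in\Hs$. It solves (\ref{steady}) with the force $-\tau\triangle U_0$. Add a wave of amplitude and wavelength $\tau^{1/2}$ whose Dirichlet integral is much larger than that of $U_0$. If $U_0$ amplifies the wave, very little force is needed to maintain it. The wave then drains energy from the streamlines it occupies, and this energy must be replaced.

A perturbation of the head pressure carries energy along streamlines at no cost. To pass energy from one family of streamlines to another we apply two opposite forces. When the two families are close together, this pair of forces is small in $\|\cdot\|_{-1}$. Our flow $U_0$ consists of infinitely many nested cells, each touching the next, so energy can be handed inward from infinity.

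For functions $\varphi,\Gamma$ of $(r,z)$ put $\psi=r^2\varphi$ and
\[
u=u[\varphi,\Gamma]=r^{-1}(-\psi_z\,e_r+\psi_r\,e_z+\Gamma\,e_\theta).
\]
This field is divergence free and $u\cdot\nabla\psi=0$. The azimuthal component of its curl is $-r\triangle_5\varphi$. The identity $u\cdot\nabla u=\nabla|u|^2/2+(\nabla\times u)\times u$ becomes
\begin{equation}\label{identity}
u\cdot\nabla u\equiv-(\triangle_5\varphi)\nabla\psi-r^{-2}\Gamma\nabla\Gamma+r^{-1}(u\cdot\nabla\Gamma)\,e_\theta .
\end{equation}

Let $\vartheta(y)=y-\arctan y$, which is increasing. Define $\mu_0<b$ and $\lambda$ by
\[
\vartheta(\mu_0)=\pi,\qquad \vartheta(b)=\vartheta(1/4)+\pi,\qquad \lambda=4b .
\]
Since $\vartheta(4.49)<3.14<\vartheta(1/4)+\pi<3.147<\vartheta(4.5)$, we have $4.49<b<4.5$. The \textit{cells} are
\[
\Omega_0=\{\rho<1\},\qquad \Omega_k=\{\lambda^{k-1}<\rho<\lambda^k\}\quad(k\geq1).
\]
Put $\mu_k=b\lambda^{-k}$ for $k\geq1$, and let $\mu$ be the function equal to $\mu_k$ on $\Omega_k$.

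\begin{Lemma}\label{base}
Let $\varphi_0(\rho)$ be the regular radial solution of $-\triangle_5\varphi_0=\mu^2\varphi_0$ with $\varphi_0(0)=1$. Then $\varphi_0$ is $C^2$, has the sign $(-1)^k$ on $\Omega_k$, and has a simple zero at each $\rho=\lambda^k$, $k\geq0$. Moreover
\begin{equation}\label{selfsimilar}
\varphi_0(\lambda\rho)=-\lambda^{-\alpha}\varphi_0(\rho)\quad\text{for }\rho\geq1,\qquad\text{where}\quad\tfrac12<\alpha<\tfrac{13}{25}.
\end{equation}
\end{Lemma}

\begin{proof}
In each cell $g=\rho^2\varphi_0$ solves $g''+(\mu^2-2\rho^{-2})g=0$. It is therefore a multiple of
\[
\sqrt{1+y^{-2}}\,\sin(\vartheta(y)-\mathrm{const}),\qquad y=\mu\rho .
\]
In $\Omega_0$ the constant is zero, so the first zero is at $\rho=1$. In $\Omega_k$, $k\geq1$, the variable $y$ runs from $1/4$ to $b$. If $g$ vanishes at the inner end, its next zero is thus the outer end. In particular $\mu^2\varphi_0$ is continuous and $\varphi_0$ is $C^2$.

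At a zero, the $y$-derivative of the displayed function has modulus $y/\sqrt{1+y^2}$. This gives
\[
\varphi_0'(\lambda^k)=-\lambda^{-1-\alpha}\varphi_0'(\lambda^{k-1}),\qquad \lambda^{2\alpha}=\tfrac{16}{17}(1+b^2),
\]
and the scaling law follows from uniqueness for the ODE. Finally $17.96<\lambda<18<\lambda^{2\alpha}<20<\lambda^{1.04}$.
\end{proof}

We set $\psi_0=r^2\varphi_0$ and $U_0=u[\varphi_0,\mu\psi_0]$. By (\ref{identity}), $U_0\cdot\nabla U_0\equiv0$. By (\ref{selfsimilar}) and the simplicity of the zeros,
\begin{equation}\label{phi0}
|\nabla^j\varphi_0|\leq C\langle\rho\rangle^{-\alpha-j}\quad(j\leq2),\qquad |\varphi_0|\geq C^{-1}\langle\rho\rangle^{-1-\alpha}\min_{k\geq0}|\rho-\lambda^k| .
\end{equation}
Since $\alpha>1/2$, it follows that $U_0\in\Hs$.

The next lemma is applied to real and imaginary parts.

\begin{Lemma}\label{osc}
Let the vector field $G$ and the function $g$ be smooth and compactly supported in $\Omega_0\cap\{\nabla\psi_0\neq0\}$. As $N\to\infty$,
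\[
\|Ge^{iN\psi_0}\|_{-1}\leq N^{-1}\big\|G/|\nabla\psi_0|\big\|_2+O(N^{-2}),\qquad \|ge^{iN\psi_0}\nabla\psi_0\|_{-1}=O(N^{-2}).
\]
\end{Lemma}

\begin{proof}
With $F=G\otimes\nabla\psi_0/|\nabla\psi_0|^2$ we have
\[
iN\,Ge^{iN\psi_0}=\dv(Fe^{iN\psi_0})-e^{iN\psi_0}\dv F .
\]
This gives a bound $O(N^{-1})$. Applying that bound to the last term proves the first claim. The second follows from the first, because $iN\,ge^{iN\psi_0}\nabla\psi_0\equiv-e^{iN\psi_0}\nabla g$.
\end{proof}

\section{Steady Flows Driven from Infinity}

In this section the viscosity is a small parameter $\tau$. Subsection 3.1 solves the equation for $\varphi_0$ with a source. Subsection 3.2 constructs the wave, and Subsection 3.3 chooses the source which supplies it with energy. The pieces are assembled in Subsection 3.4.

The parameters are chosen in this order: an amplitude $K$ and a cutoff $\zeta$, then a small number $\epsilon$, then $\tau$. Constants in a bound $O(\epsilon^a)$ may depend on $K$ and $\zeta$. Constants in a bound $O(\tau^a)$ may also depend on $\epsilon$. The constants $c_0,C_0,D_0$ are absolute.

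\subsection{An Existence Theorem}

\begin{Theorem}\label{exist}
Let $S=S(r,z)$ satisfy $|S|\leq C\langle\rho\rangle^{-23/8}$. Then
\[
-\triangle_5\varphi_1-\mu^2\varphi_1=S
\]
has a solution $\varphi_1(r,z)\in C^1(\R^5)$ with
\begin{equation}\label{phi1}
|\varphi_1|+\langle\rho\rangle|\nabla\varphi_1|\leq C'\langle\rho\rangle^{-7/8},\qquad \nabla^2\varphi_1\in L^2(\R^5).
\end{equation}
\end{Theorem}

\begin{proof}
Put $t=\log\rho$, $y=\rho^{3/2}\varphi_1$, $q=\mu^2\rho^2$ and $\Theta=\rho^{7/2}S$. On spherical harmonics of degree $j$ on $S^4$ the equation reads
\begin{equation}\label{mode}
-y''+(j+\tfrac32)^2y-qy=\Theta ,
\end{equation}
and $|\Theta|\leq C\min\{e^{7t/2},e^{5t/8}\}$. We look for a solution with
\begin{equation}\label{weight}
\sup_{t\in\R}e^{-5t/8}\|y(t)\|_{L^2(S^4)}<\infty .
\end{equation}
For $t\geq0$ the function $q$ has period $L=\log\lambda>2.88$. On the whole line it is bounded by the $L$-periodic function equal to $b^2e^{2t}$ on $(-L,0)$. So $q\leq b^2$, and its $L^2$ norm on any interval of length $L$ is at most $b^2/2$.

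\textit{Degrees $j\geq2$.} We treat these together. The Green's function of the operator $-\partial_t^2+(j+\frac32)^2$ is at most $\frac17e^{-7|t|/2}$. In the norm (\ref{weight}), multiplication by $q$ followed by this Green's operator therefore has norm at most
\[
\sup_t\frac17\int_\R e^{-23|s|/8}q(t+s)\,ds\leq\frac{b^2}{7}\Big(\frac12\sqrt{\frac8{23}}+\frac{16}{23}e^{-23L/16}\Big)<0.9 .
\]
Here we used the Cauchy-Schwarz inequality on $|s|\leq L/2$, and $q\leq b^2$ elsewhere. A Neumann series gives the solution.

\textit{Degrees $j=0,1$.} The homogeneous equations have the solutions
\[
y_0=\rho^{3/2}\varphi_0,\qquad y_1=\rho^{3/2}\varphi_0' .
\]
For the second one, differentiate the equation for $\varphi_0$ in $z$ and recall that $\varphi_0$ vanishes where $\mu$ jumps. For $t\geq0$ we have $y_j(t+L)=-e^{\kappa_jL}y_j(t)$ with $\kappa_j=\frac32-j-\alpha\neq0$. The period map has determinant one. Hence there is a second solution $\tilde y_j$ with the reciprocal multiplier, which we normalize by $y_j'\tilde y_j-y_j\tilde y_j'=1$. So
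\begin{align*}
y_j&=O(e^{\kappa_jt}), & \tilde y_j&=O(e^{-\kappa_jt}) &&\text{as }t\to+\infty,\\
y_j&=O(e^{(j+3/2)t}), & \tilde y_j&=O(e^{-(j+3/2)t}) &&\text{as }t\to-\infty .
\end{align*}
Denoting again by $\Theta$ its component of degree $j$, we take
\begin{align*}
y&=\tilde y_0\int_{-\infty}^ty_0\Theta+y_0\int_t^\infty\tilde y_0\Theta&&(j=0),\\
y&=\tilde y_1\int_{-\infty}^ty_1\Theta-y_1\int_{-\infty}^t\tilde y_1\Theta&&(j=1).
\end{align*}
Because $\kappa_0>5/8>|\kappa_1|$, the integrals converge and (\ref{weight}) holds.

The construction preserves the symmetry of $S$. It gives a solution away from the origin with $\|\varphi_1(\rho\,\cdot)\|_{L^2(S^4)}\leq C\rho^{-7/8}$. Such a singularity is removable in $\R^5$. Since $\mu\leq C\langle\rho\rangle^{-1}$, interior $W^{2,p}$ estimates on a fixed ball and on rescaled dyadic annuli yield (\ref{phi1}).
\end{proof}

\subsection{The Wave $w$}

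On the part of the axis inside $\Omega_0$ we have $U_0=c(z)e_z$, where $c(z)=2\varphi_0(|z|)$ is positive and vanishes linearly at $z=\pm1$. Let $\zeta\in C_0^\infty(-1,1)$ equal one on $[-\frac12,\frac12]$, and put
\[
J(\zeta)=\int_{-1}^1c\,|\zeta'|^2\,dz .
\]
Since $c\leq C(1-|z|)$, logarithmic cutoffs make $J(\zeta)$ as small as we please. This is why the wave can be maintained by a small force.

Choose $\delta\in(0,\frac12)$ so that $\zeta$ is supported in $|z|\leq1-\delta$. Let
\[
B=\{\rho<1-\delta/2\},\qquad \sigma=\psi_0/\epsilon,\qquad \mathcal{T}=B\cap\{1\leq\sigma\leq2\}.
\]
As $\varphi_0$ is bounded below on $B$, the set $\mathcal{T}$ is a thin tube on which $r$ is comparable to $\sqrt\epsilon$. On it $(\sigma,z)$ are coordinates, and
\begin{equation}\label{tube}
\begin{aligned}
r^2c&=2\epsilon\sigma(1+O(\epsilon)), & \partial_r\psi_0&=rc\,(1+O(\epsilon)),\\
\partial_z\psi_0&=O(\epsilon), & dx&=2\pi\epsilon\,c^{-1}(1+O(\epsilon))\,d\sigma\,dz .
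\end{aligned}
\end{equation}
Fix $\chi\in C_0^\infty(1,2)$ with $\chi\geq0$ and $\int\chi=1$. For $K\geq1$ define
\[
A=K\chi(\sigma)e^{-2\sigma z}\zeta(z)\quad\text{in }B,\qquad A=0\quad\text{outside }B .
\]
For small $\epsilon$ this is a smooth function with compact support in $B\setminus\{r=0\}$. With $N=(\tau\epsilon)^{-1/2}$, the wave and its mean centrifugal term are
\[
w=\sqrt\tau\,\frac{A}{r}\cos(N\psi_0)\,e_\theta,\qquad Z=\frac{A^2}{4}\nabla(r^{-2}).
\]
The field $w$ is divergence free, and $Z$ does not depend on $\tau$.

\begin{Lemma}\label{wave}
Let $E=U_0\cdot\nabla w+w\cdot\nabla U_0+w\cdot\nabla w-\tau\triangle w-\tau Z$. For small $\epsilon$,
\begin{align}
\liminf_{\tau\to0}\|\nabla w\|_2&\geq c_0K,\label{wlower}\\
\limsup_{\tau\to0}\tau^{-1}\|E\|_{-1}&\leq C_0K\sqrt{J(\zeta)}+O(\sqrt\epsilon).\label{werror}
\end{align}
\end{Lemma}

\begin{proof}
The leading part of $\nabla w$ comes from differentiating the cosine, and $\sin^2(N\psi_0)$ converges weakly to $1/2$. By (\ref{tube}),
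\[
\lim_{\tau\to0}\|\nabla w\|_2^2=\frac1{2\epsilon}\int\frac{A^2|\nabla\psi_0|^2}{r^2}\,dx=\pi\iint A^2c\,d\sigma\,dz+O(\epsilon).
\]
Restricting the last integral to $|z|\leq1/2$ gives (\ref{wlower}).

Write $w=r^{-1}\gamma e_\theta$. The azimuthal component of $U_0$ in $B$ is $\mu_0r\varphi_0$, so
\begin{align*}
U_0\cdot\nabla w+w\cdot\nabla U_0&=r^{-1}(U_0\cdot\nabla\gamma)e_\theta-2\mu_0\varphi_0r^{-1}\gamma\,e_r,\\
w\cdot\nabla w&=\tfrac12\gamma^2\nabla(r^{-2})=\tau Z+\tau Z\cos(2N\psi_0),\\
\tau\triangle w&=-\epsilon^{-1}|\nabla\psi_0|^2w+\tau^{3/2}\big(NG_1\sin(N\psi_0)+G_2\cos(N\psi_0)\big).
\end{align*}
Here $G_1,G_2$ are smooth, supported in $\mathcal{T}$, and independent of $\tau$. By Lemma \ref{osc}, the terms containing $G_1$, $G_2$ and $\cos(2N\psi_0)$ are $O(\tau^{3/2})$ in $\|\cdot\|_{-1}$. Since $U_0\cdot\nabla\psi_0=0$, what remains of $E$ is $E_1+E_2$, where
\[
E_1=\sqrt\tau\,\frac{R}{r}\cos(N\psi_0)e_\theta,\qquad E_2=-2\mu_0\sqrt\tau\,\frac{\varphi_0A}{r}\cos(N\psi_0)e_r,
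\]
and $R=U_0\cdot\nabla A+\epsilon^{-1}|\nabla\psi_0|^2A$.

By (\ref{tube}), with $\partial_z$ taken at fixed $\sigma$,
\[
R=c\,(\partial_zA+2\sigma A)+O(\epsilon)=Kc\,\chi(\sigma)e^{-2\sigma z}\zeta'(z)+O(\epsilon).
\]
Also $r|\nabla\psi_0|=2\epsilon\sigma(1+O(\epsilon))$ and $\sqrt\tau/N=\tau\sqrt\epsilon$. Lemma \ref{osc} now gives
\begin{align*}
\limsup_{\tau\to0}\tau^{-2}\|E_1\|_{-1}^2&\leq\epsilon\int\frac{R^2}{r^2|\nabla\psi_0|^2}\,dx\\
&=\frac\pi2\iint\frac{R^2}{\sigma^2c}\,d\sigma\,dz+O(\epsilon)\leq C_0^2K^2J(\zeta)+O(\epsilon).
\end{align*}

In $E_2$ substitute $e_r=(\nabla\psi_0-\partial_z\psi_0\,e_z)/\partial_r\psi_0$. The part along $\nabla\psi_0$ is $O(\tau^{3/2})$ by the second estimate of Lemma \ref{osc}. The other part is $\sqrt\tau\,G\cos(N\psi_0)$ with $|G|=O(1)$, by (\ref{tube}). The tube has volume $O(\epsilon)$, and on it $|\nabla\psi_0|$ is comparable to $\sqrt\epsilon$. Hence $\|G/|\nabla\psi_0|\|_2=O(1)$, and $\limsup_{\tau\to0}\tau^{-1}\|E_2\|_{-1}=O(\sqrt\epsilon)$.
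\end{proof}

\subsection{Transport of Energy between the Cells}

The term $\tau Z$ is not small and must be cancelled. By (\ref{identity}), a source $\tau S$ in the equation for $\varphi$ produces, to first order, the term $\tau S\nabla\psi_0$.

\begin{Lemma}\label{transport}
For small $\epsilon$ there is a function $S(r,z)$, independent of $\tau$, such that $\langle\rho\rangle^{23/8}S$ is bounded and
\[
\|S\nabla\psi_0+Z\|_{-1}=O(\sqrt\epsilon).
\]
\end{Lemma}

\begin{Remark}
The number $F$ in the proof is proportional to the power drawn by the wave. The same $F$ appears in every cell, and so becomes an energy flux from infinity.
\end{Remark}

\begin{proof}
\textit{Step 1: the tube.} In the coordinates $(\psi_0,z)$ write $Z=Z_1\nabla\psi_0+Z_2\nabla z$. Since $r^{-2}=\varphi_0/\psi_0$, we have $Z_2=A^2\partial_z\varphi_0/(4\psi_0)$, with the derivative taken at fixed $\psi_0$. Thus $Z_2=O(\epsilon^{-1})$. Put
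\[
h_0(\psi)=\int_{-1}^1Z_2(\psi,z)\,dz,\qquad F=\int_\R h_0\,d\psi .
\]
Then $h_0\in C_0^\infty(\epsilon,2\epsilon)$ and $|F|\leq\|h_0\|_1=O(1)$. On $\mathcal{T}$ define
\[
\Pi=\int_{-1}^zZ_2(\psi_0,z')\,dz',\qquad S=\partial_{\psi_0}\Pi-Z_1,
\]
and set $\Pi=S=0$ in the rest of $B$. Then $S\nabla\psi_0+Z=\nabla\Pi$ in $B$.

\textit{Step 2: the cells.} For $k\geq1$ let
\[
\epsilon_k=\epsilon\lambda^{k(2-\alpha-1/25)},\qquad h_k(\psi)=(-1)^k\frac{F}{\epsilon_k}\,\chi\Big(\frac{(-1)^k\psi}{\epsilon_k}\Big).
\]
For every $k\geq0$, the function $h_k$ is supported where $\psi$ has the sign $(-1)^k$, and
\begin{equation}\label{cancel}
\int_\R(h_k+h_{k+1})\,d\psi=0 .
\end{equation}
Let $s$ be a smooth function of $z/\rho$ which equals $0$ for $z/\rho\leq-1/2$ and $1$ for $z/\rho\geq1/2$. In $\Omega_k\setminus B$ define
\[
\Pi=h_k(\psi_0)\,s,\qquad S=h_k'(\psi_0)\,s .
\]
These formulas agree with those of Step 1 near $\partial B$. Indeed $|z|>1-\delta$ at the two ends of the tube, and there Step 1 gives $\Pi=0$ at the lower end and $\Pi=h_0(\psi_0)$ at the upper end. Both functions vanish near the spheres $\rho=\lambda^k$, so they are smooth in $\R^3$. In $\Omega_k$, $k\geq1$, we have $|S|\leq C|F|\epsilon_k^{-2}$. This is the required decay, because $2(2-\alpha-\frac1{25})>\frac{23}8$.

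We have arranged that
\[
S\nabla\psi_0+Z=\nabla\Pi-g,\qquad
g=\begin{cases}0&\text{in }B,\\ h_k(\psi_0)\nabla s&\text{in }\Omega_k\setminus B.\end{cases}
\]

\textit{Step 3: the estimate of $g$.} Where $\nabla s\neq0$ we have $r\geq\rho/2$. By (\ref{phi0}), $g$ is therefore supported in the disjoint layers
\[
\Lambda_k=\{|\rho-\lambda^k|\leq C\epsilon\lambda^{k(1-1/25)},\ |z|\leq\rho/2\},\qquad k\geq0 .
\]
On $\Lambda_k$ the quantity $|\partial_\rho\psi_0|$ is comparable to $\lambda^{k(1-\alpha)}$, and $|\partial_\rho^2\psi_0|\leq C\lambda^{-k\alpha}$. Because of the signs of the supports, $g=(h_k+h_{k+1})(\psi_0)\nabla s$ on $\Lambda_k$.

Let $H_k(\psi)=\int_{-\infty}^\psi(h_k+h_{k+1})$. It is bounded by $2\|h_0\|_1$. By (\ref{cancel}), $H_k(\psi_0)$ vanishes on both spherical faces of $\Lambda_k$, provided the constant in the definition of $\Lambda_k$ is large enough. For $\phi\in\mathcal{V}$ we integrate by parts along rays:
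\[
\int_{\Lambda_k}g\cdot\phi\,dx=-\int_{\Lambda_k}H_k(\psi_0)\,\rho^{-2}\,\partial_\rho\Big(\frac{\rho^2\,\nabla s\cdot\phi}{\partial_\rho\psi_0}\Big)\,dx .
\]
We have $|\nabla s|\leq C/\rho$ and $|\Lambda_k|\leq C\epsilon\lambda^{k(3-1/25)}$. So the right side is bounded by
\[
C\|h_0\|_1\lambda^{-k(2-\alpha)}|\Lambda_k|^{1/2}\big(\|\nabla\phi\|_2+\|\phi/\rho\|_2\big)
\leq C\|h_0\|_1\sqrt\epsilon\,\lambda^{k(\alpha-13/25)}\|\nabla\phi\|_2,
\]
where Hardy's inequality was used. The sum over $k$ converges by (\ref{selfsimilar}).
\end{proof}

\subsection{The Limit of Small Viscosity}

\begin{Theorem}\label{small}
Let $\eta>0$. For all sufficiently small $\tau$ there is an axisymmetric field $V\in\Hs$ with $|V|\leq D_0\langle\rho\rangle^{-\alpha}$, $\|\nabla V\|_2\geq1$ and
\[
\|V\cdot\nabla V-\tau\triangle V\|_{-1}\leq\eta\,\tau\|\nabla V\|_2 .
\]
\end{Theorem}

\begin{proof}
Take $S$ from Lemma \ref{transport} and the corresponding $\varphi_1$ from Theorem \ref{exist}. Put
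\[
\varphi=\varphi_0+\tau\varphi_1,\qquad\psi=r^2\varphi,\qquad\psi_1=r^2\varphi_1 .
\]

\textit{Step 1: the perturbed cells.} By (\ref{phi0}) and (\ref{phi1}), the functions $\varphi$ and $\varphi_0$ have the same sign outside the layers
\[
\Sigma_k=\{|\rho-\lambda^k|\leq C\tau\lambda^{k(1+\alpha-7/8)}\},\qquad k\geq0,
\]
where $C$ does not depend on $\tau$ or $k$. For small $\tau$ these layers are disjoint and do not meet $B$. Define $\tilde\mu=\mu$ outside them. In $\Sigma_k$ let $\tilde\mu=\mu_k$ where $(-1)^k\varphi>0$, and $\tilde\mu=\mu_{k+1}$ elsewhere.

Then $\tilde\mu\varphi$ is locally a Lipschitz function of $\varphi$, and $\Gamma=\tilde\mu\psi$ is locally a Lipschitz function of $\psi$. The field $u=u[\varphi,\Gamma]$ satisfies
\[
|u|\leq C(|\varphi|+r|\nabla\varphi|),\qquad|\nabla u|\leq C\big(\langle\rho\rangle^{-1}|\varphi|+|\nabla\varphi|+r|\nabla^2\varphi|\big).
\]
The measure $r^2dx$ is a multiple of Lebesgue measure on $\R^5$. Hence (\ref{phi0}) and (\ref{phi1}) show that $u\in\Hs$ and that, for small $\tau$,
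\begin{equation}\label{ubound}
\|\nabla u\|_2\leq D_0,\qquad|u|\leq\tfrac12D_0\langle\rho\rangle^{-\alpha},\qquad\|u-U_0\|_{L^\infty(B)}=O(\tau).
\end{equation}

\textit{Step 2: the equation.} We have $u\cdot\nabla\Gamma=0$, $\Gamma\nabla\Gamma=\tilde\mu^2\psi\nabla\psi$ and $-\triangle_5\varphi=\mu^2\varphi+\tau S$ almost everywhere. So (\ref{identity}) gives
\[
u\cdot\nabla u\equiv\tau S\nabla\psi+(\mu^2-\tilde\mu^2)\varphi\nabla\psi .
\]
Let $V=u+w$. With $E$ as in Lemma \ref{wave},
\begin{equation}\label{total}
V\cdot\nabla V-\tau\triangle V\equiv-\tau\triangle u+\tau(S\nabla\psi_0+Z)+E+I+II+III,
\end{equation}
where
\begin{gather*}
I=\tau^2S\nabla\psi_1,\qquad II=(\mu^2-\tilde\mu^2)\varphi\nabla\psi,\\
III=\dv\big((u-U_0)\otimes w+w\otimes(u-U_0)\big).
\end{gather*}

\textit{Step 3: the remainders.} Since $|S\nabla\psi_1|\leq C\langle\rho\rangle^{-11/4}$, we have $\|I\|_{6/5}=O(\tau^2)$.

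Where $\tilde\mu\neq\mu$, the functions $\varphi$ and $\varphi_0$ do not have the same sign, so $|\varphi|\leq\tau|\varphi_1|$. Thus $II$ is supported in the layers $\Sigma_k$, and there $|II|\leq C\tau\lambda^{-k(15/8+\alpha)}$. Since $|\Sigma_k|\leq C\tau\lambda^{k(17/8+\alpha)}$,
\[
\|II\|_{6/5}\leq C\tau^{11/6}\sum_{k\geq0}\lambda^{-k(5/48+\alpha/6)}=O(\tau^{11/6}).
\]

Finally $w$ is supported in $B$ and $\|w\|_\infty=O(\sqrt\tau)$. By (\ref{ubound}), $\|III\|_{-1}=O(\tau^{3/2})$, and the pointwise bound on $V$ holds for small $\tau$.

\textit{Step 4: choice of the parameters.} Insert these estimates, (\ref{ubound}) and Lemmas \ref{wave} and \ref{transport} in (\ref{total}). We obtain
\begin{align*}
\limsup_{\tau\to0}\tau^{-1}\|V\cdot\nabla V-\tau\triangle V\|_{-1}&\leq D_0+C_0K\sqrt{J(\zeta)}+O(\sqrt\epsilon),\\
\liminf_{\tau\to0}\|\nabla V\|_2&\geq c_0K-D_0 .
\end{align*}
Choose $K$ so that $c_0K-D_0>\max\{1,(D_0+2)/\eta\}$. Then choose $\zeta$ so that $C_0K\sqrt{J(\zeta)}\leq1$, and finally $\epsilon$ so that the term $O(\sqrt\epsilon)$ is at most one.
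\end{proof}

\section{Energy Balance and Uniqueness of Solutions}

We now restore the given viscosity, smooth the solution, and deduce the theorems of the introduction.

\subsection{Smooth Solutions with Fixed Viscosity}

\begin{proof}[Proof of Theorem \ref{main}]
The substitution $(U,f)\mapsto(\nu U,\nu^2f)$ reduces the theorem to the case $\nu=1$. Let $\eta_1$ be small, and take $V$ from Theorem \ref{small} with $\eta_1$ in place of $\eta$. Define
\[
W(x)=\frac1{\tau\ell}\,V\Big(\frac x\ell\Big),\qquad\ell=\tau^{-2}\|\nabla V\|_2^2,\qquad g=\mathbb{P}(W\cdot\nabla W)-\triangle W .
\]
A change of variables gives
\[
\|\nabla W\|_2=1,\qquad\|g\|_{-1}\leq\eta_1,\qquad\|W\|_\infty\leq D_0\tau .
\]

Let $\omega\geq0$ be a radial mollifier supported in the unit ball, and put $U=\omega*W$. This field is smooth, axisymmetric and $O(|x|^{-\alpha})$. It satisfies $\|U\|_{C^m}\leq C_m\tau$ and $\triangle U\in X$. It solves (\ref{steady}) with the smooth force
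\[
f=\omega*g+\mathbb{P}\dv Q,\qquad Q=U\otimes U-\omega*(W\otimes W).
\]
For $|y|\leq1$ we have $\|U-W(\cdot-y)\|_2\leq2\|\nabla W\|_2$, so $\|Q\|_2\leq C\tau$. For $j\geq1$, the derivatives of order $j$ of each of the two terms in $Q$ have $L^2$ norm at most $C_j\|W\|_\infty\|\nabla W\|_2$. Therefore
\[
\|f\|_X+\|f\|_{H^m}\leq C_m(\eta_1+\tau).
\]

The mollification hardly changes the Dirichlet integral. Indeed $\triangle W=\mathbb{P}\dv(W\otimes W)-g$, and so
\begin{align*}
\|\nabla(W-U)\|_2&=\|\triangle W-\omega*\triangle W\|_{-1}\\
&\leq2\eta_1+\|W\otimes W-\omega*(W\otimes W)\|_2\leq2\eta_1+C\tau .
\end{align*}
Thus $\frac12\leq\|\nabla U\|_2\leq1$ when $\eta_1$ and $\tau$ are small. A dilation $U\mapsto aU(ax)$, $f\mapsto a^3f(ax)$ with a suitable $a\in[M^2,4M^2]$ gives (i). It multiplies the norms in (ii) and (iii) by factors bounded in terms of $M$ and $m$. Taking $\eta_1$ and then $\tau$ small enough finishes the proof.
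\end{proof}

\subsection{Failure of the Energy Equality}

\begin{proof}[Proof of Theorem \ref{consequences}]
Let $U$ and $f$ be given by Theorem \ref{main}.

(i) If $\eta<\nu M$, then $\langle f,U\rangle\leq\eta M<\nu\|\nabla U\|_2^2$. The field $-U$ solves (\ref{steady}) with the force $\tilde f=f+2\nu\triangle U\in X$, and
\[
\langle\tilde f,-U\rangle=2\nu\|\nabla U\|_2^2-\langle f,U\rangle>\nu\|\nabla U\|_2^2 .
\]

(ii) Let $U_1\in L^2\cap\Hs$ be a solution with the force $f_1$. Then $U_1+U$ is a D-solution with the force
\[
f_1+f+\mathbb{P}\dv(U_1\otimes U+U\otimes U_1).
\]
If $m\geq1$, this force is within $C\eta(1+\|U_1\|_{H^1})$ of $f_1$ in $X$. On the other hand $\|\nabla(U_1+U)\|_2\geq M-\|\nabla U_1\|_2$, and $M$ and $\eta$ are independent.

(iii) Use Theorem \ref{main} with $M+1$ and $m+3$ in place of $M$ and $m$. The field $\mathcal{A}(x)=\int_0^1t\,U(tx)\times x\,dt$ satisfies $\nabla\times\mathcal{A}=U$. Fix $\xi\in C_0^\infty$ equal to one near $\R^3\setminus\mathcal{D}$, and let $Y=\nabla\times(\xi\mathcal{A})$. Then $Y$ has a fixed compact support and $\|Y\|_{C^{m+2}}\leq C\eta$. The field $U-Y$ vanishes near $\R^3\setminus\mathcal{D}$ and solves (\ref{steady}) with the force
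\[
f+\nu\triangle Y-\dv(U\otimes Y+Y\otimes U-Y\otimes Y).
\]
For small $\eta$, its Dirichlet norm is at least $M$ and this force has size at most $C\eta$ in the stated norms.
\end{proof}

\subsection{The Linear System}

\begin{proof}[Proof of Theorem \ref{linear}]
Take $U$ and $f$ from Theorem \ref{main} with $M=1$ and $\|f\|_X\leq\nu\eta$. The drift $U$ is bounded and divergence free. In each ball $B_R$ the Lax-Milgram theorem therefore gives a divergence free field $Y_R\in H^1_0(B_R)$ with
\[
U\cdot\nabla Y_R+\nabla p=\nu\triangle Y_R+f,\qquad\|\nabla Y_R\|_2\leq\nu^{-1}\|f\|_{-1}\leq\eta .
\]
A weak limit as $R\to\infty$ is a solution $Y\in\Hs$ of the same linear system in $\R^3$, with $\|\nabla Y\|_2\leq\eta$. The field $U$ also solves this system. Hence $v=U-Y$ solves the homogeneous system, and $\|\nabla(v-U)\|_2\leq\eta$. It is smooth by interior regularity for the Stokes system.
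\end{proof}

\end{document}
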